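# Patterson's conjecture for cubic exponential sums over the rational integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cubic $f\in\mathbb Z[x]$ we prove that $\sum_{c\le X}\sum_{j\bmod c}e(f(j)/c)=k(f)X^{4/3}+O(X^{7/6+\varepsilon})$. This settles the cubic case of a conjecture of Patterson. We express $\operatorname{Re}k(f)$ as a product of local densities. It is positive for monic $f$, but it can be zero or negative in general.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. For $f(x)=Ax^3+Bx^2+Cx+D\in\mathbb Z[x]$ with $A\neq0$, put
$$S(f,c)=\sum_{j\bmod c}e\big(f(j)/c\big).$$
Patterson [P2, P3] conjectured that $\sum_{c\le X}S(f,c)\sim k(f)X^{4/3}$. In [P2] he also expected that $\operatorname{Re}k(f)>0$ and $\operatorname{Im}k(f)=0$.

### Previous results

- For the monomials $f=Ax^3$, Patterson [P1] proved the conjecture with error $O(X^{5/4+\varepsilon})$.
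- For general $f$, estimating each term gives $O(X^{3/2+\varepsilon})$. Kowalski and Soundararajan [KS], following Hooley and Fouvry–Michel, proved $\sum|S(f,c)|\ll X^{3/2}(\log X)^{-\gamma}$ over squarefree $c\le X$, for some $\gamma>0$. I know of no earlier power saving, even for $x^3+x$.
- Livné and Patterson [LP] proved an analogue over $\mathbb Z[e^{2\pi i/3}]$ with error $O(X^{5/4+\varepsilon})$, under restrictions on the coefficients and moduli. Louvel [Lo] refined it. Their method needs cube roots of unity in the ground field, and Louvel notes that it does not reach moduli in $\mathbb Z$.

This conjecture is different from Patterson's conjecture on cubic Gauss sums at primes, which is treated in [DR, OA].

### New results

Let $\Delta=B^2-3AC$ and $\chi=\left(\frac{-3}{\cdot}\right)$. For a prime $p$ and $i\ge-1$, let
$$M_i=\operatorname{vol}\{(j,z)\in\mathbb Z_p\times\mathbb Q_p:\ |f(z)-f(j)|_p\le p^{-i}\},\qquad k_p=\sum_{i\ge0}\Big(M_i-\frac{M_{i-1}}p\Big).\tag{1}$$
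Factoring $f(z)-f(j)$ over $\overline{\mathbb Q}_p$ shows that $M_i\ll p^{-i/3}$, so the series converges. We shall see that
$$k_p=\Big(1-\frac{\chi(p)}{p^2}\Big)\sum_{0\le i\le v_p(\Delta)}\frac{\chi(p)^i}{p^i}\qquad(p\nmid 3A).\tag{2}$$
Taking the primes in increasing order, define the real number
$$k_0(f)=\frac34\,c_*\,|A|^{-1/3}\prod_pk_p,\qquad c_*=\int_{\mathbb R}e(z^3)\,dz=\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.$$

**Theorem 1.** *For every cubic $f\in\mathbb Z[x]$ there is a constant $k(f)$ such that*
$$\sum_{c\le X}S(f,c)=k(f)X^{4/3}+O_{f,\varepsilon}(X^{7/6+\varepsilon}).$$
*If $\Delta\ne0$, then $k(f)=k_0(f)$. If $\Delta=0$, then $\operatorname{Re}k(f)=k_0(f)$.*

The exponent $7/6$ is the one in Kuznetsov's bound for sums of Kloosterman sums. With a smooth weight we obtain square-root cancellation in the sum over $c$.

**Theorem 2.** *For $W\in C_c^\infty(0,\infty)$ and $X\ge2$,*
$$\sum_{c\ge1}\operatorname{Re}S(f,c)\,W(c/X)=\frac43k_0(f)X^{4/3}\int_0^\infty W(u)u^{1/3}\,du+O_{f,W}(X\log X).$$

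**Corollary 3.** *If $f$ is monic, then $\operatorname{Re}k(f)>0$. Moreover*
$$k(x^3+x)=\frac{c_*}{2L(2,\chi)}=0.536\ldots,\qquad k(9x^3+x)=0,\qquad k(16x^3+8x^2-x)<0.$$

Thus the expected positivity fails in general, and the conjecture must be read as allowing $k(f)=0$. I do not evaluate $\operatorname{Im}k(f)$ when $\Delta=0$. I have also not compared (1) with the formula proposed in [P3] for $Ax^3+Cx$.

### Method

The starting point is the idea of Hoffstein, Jung and Lee [HJL]. They pair a Poincaré series with $|\theta|^2$, where $\theta$ is the cubic theta function, and evaluate the pairing in two ways. The function $|\theta|^2$ is not square integrable, and the constant term of $\theta$ produces the dominant contribution. They deduce that infinitely many symmetric cube $L$-values are nonzero.

We replace $|\theta|^2$ by the theta function of $\mathrm{Sp}_4$, pulled back through $\mathrm{Sym}^3:\mathrm{SL}_2\to\mathrm{Sp}_4$. Ginzburg–Rallis–Soudry [GRS] and Mao–Rallis [MR] used this function to study the cubic Shimura correspondence, and cubic exponential sums occur in the trace formula of [MR]. Unlike $\theta$, it exists over $\mathbb Q$.

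One of its Fourier coefficients is a weighted sum of the $S(f,c)$. Its constant term gives the main term through an Eisenstein series (§3). We bound the rest by a Poincaré series estimate (§4) and a count of binary cubic forms (§5).

### Notation

Replacing $x$ by $-x$, we assume $A>0$. Put
$$\beta=\frac B{3A},\qquad h=-\frac{\Delta}{3A},\qquad q(v)=Av^3+hv.$$
Then $f(j)-q(j+\beta)$ is constant. Set $S(f,-c)=\overline{S(f,c)}$. Implied constants may depend on $f$, on $\varepsilon$ and on fixed auxiliary functions.

Let $G=\mathrm{SL}_2(\mathbb R)$, let $\kappa_\theta\in G$ be rotation by $\theta$, and put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad m(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad g_y=m(\sqrt y).$$
The letter $Y$ denotes a monomial of degree $|Y|$ in a fixed basis of $\operatorname{Lie}(G)$. Let $\psi=\prod\psi_p$ be the character of $\mathbb A/\mathbb Q$ with $\psi_\infty=e$.

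## 2. The theta function

### 2.1. The Weil representation

Identify $\xi=(a,b,c,d)$ with the form $ax_1^3+3bx_1^2x_2+3cx_1x_2^2+dx_2^3$. The group $\mathrm{SL}_2$ acts by $(\xi g)(\mathbf x)=\xi(g\mathbf x)$. It preserves the symplectic form $A(ad'-3bc'+3cb'-da')$, which gives a map $\mathrm{SL}_2\to\mathrm{Sp}_4$.

The metaplectic double cover of $\mathrm{Sp}_4(\mathbb A)$ splits over $\mathrm{SL}_2(\mathbb A)$ (compare [GRS]). Indeed, by Moore's theorem [Mo], the only nontrivial double cover of $\mathrm{SL}_2(\mathbb A)$ that splits over $\mathrm{SL}_2(\mathbb Q)$ is the metaplectic one, and that cover is nontrivial over $G$. Our cover splits over $\mathrm{SL}_2(\mathbb Q)$. It is trivial over $G$, because the determinant of $\mathrm{SO}(2)\to\mathrm U(2)$ has even degree $\pm3\pm1$.

The Weil representation [We] therefore gives a representation $\omega$ of $\mathrm{SL}_2(\mathbb A)$ on $\mathcal S(\mathbb A^2)$, which is a tensor product of local representations. Since $\mathrm{SL}_2(\mathbb Q)$ is perfect, its lift is unique, so it preserves $\Phi\mapsto\sum_{\mathbb Q^2}\Phi$. The formulas of the Schrödinger model are
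$$\omega(n(x))\Phi(u,v)=\psi\big(-A(3v^2x+3uvx^2+u^2x^3)\big)\,\Phi(u,v+ux),\tag{3}$$
$$\omega(m(t))\Phi(u,v)=\chi'(t)|t|^2\,\Phi(t^3u,tv),\tag{4}$$
$$\omega(w)\Phi(u,v)=\int_{\mathbb A^2}\Phi(u',v')\,\psi\big(A(uu'+3vv')\big)\,du'dv'.\tag{5}$$
Here $\chi'$ is a unitary character of $\mathbb A^\times/\mathbb Q^\times$. The same formulas hold locally, with a constant factor in (5). Poisson summation forces the global constant to be $1$.

Let $\Phi_p$ be the indicator function of $\mathbb Z_p\times(\beta+\mathbb Z_p)$, and put $I_p(x)=\iint\omega(n(x))\Phi_p\,du\,dv$. For $p\nmid3A$,
$$I_p(x)=\int_{\mathbb Z_p^2}\psi_p\big(-Ax(3v^2-3v(ux)+(ux)^2)\big)\,du\,dv.$$
This equals $1$ for $x\in\mathbb Z_p$. If $|x|_p=p^i>1$, translating $v$ by $p^i\mathbb Z_p$ shows that only $ux\in\mathbb Z_p$ contributes. What remains is $p^{-i}$ times the normalized Gauss sum modulo $p^i$ of a binary quadratic form of discriminant $-3$. That Gauss sum is $\chi(p)^ip^{-i}$, so
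$$I_p(x)=\chi(p)^ip^{-2i}\qquad(|x|_p=p^i\ge1).\tag{6}$$
For almost all $p$, (4), (5) and the Iwasawa decomposition of $wn(x)$ give the same formula with $\chi'_p(p)$ in place of $\chi(p)$. Hence $\chi'$ is the idele class character attached to $\chi$. In particular
$$\omega(-1)\phi(u,v)=-\phi(-u,-v)\qquad(\phi\in\mathcal S(\mathbb R^2)).\tag{7}$$

### 2.2. Removing the constant term

Choose a multiple $N$ of $6A$ such that $\bigotimes_p\Phi_p$ is fixed by the principal congruence subgroup of level $N$. Put $\Gamma=\Gamma(N)$. For $\phi\in\mathcal S(\mathbb R^2)$, let $\Phi=\phi\otimes\bigotimes_p\Phi_p$ and
$$\Theta_\phi(g)=\sum_{z\in\mathbb Q^2}\omega(g)\Phi(z),\qquad \varphi(g)=\omega(g)\Phi(0).$$
On $G$, the function $\Theta_\phi$ is left $\Gamma$-invariant and equals $\sum_{u\in\mathbb Z}\sum_{v\in\beta+\mathbb Z}\omega(g)\phi(u,v)$.

For $g=n(x)m(t)k$ in adelic Iwasawa coordinates, put $\varphi_s(g)=|t|^{2s-2}\varphi(g)$. Let $\mathbf B$ be the upper triangular subgroup. For $s>1$ we have the convergent Eisenstein series and its Fourier expansion
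$$E(g,s)=\sum_{\gamma\in \mathbf B(\mathbb Q)\backslash\mathrm{SL}_2(\mathbb Q)}\varphi_s(\gamma g)=\varphi_s(g)+\sum_{r\in\mathbb Q}\int_{\mathbb A}\varphi_s(wn(x)g)\psi(-rx)\,dx.\tag{8}$$

Every $g\in G$ has a *reduced form* $\gamma\, n(x_0)g_y\kappa_\theta$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$, $|x_0|\le\frac12$ and $y\ge\frac12$. Let $[\phi]$ denote the $C^3$ norm of $\theta\mapsto\omega(\kappa_\theta)\phi(0)$.

**Lemma 4.** *The limit $E_\phi(g)=\lim_{s\downarrow1}E(g,s)$ exists and may be taken termwise in (8). Put $F_\phi=\Theta_\phi-E_\phi$. There is a continuous seminorm $\|\cdot\|_*$ on $\mathcal S(\mathbb R^2)$ such that, for $g\in G$ in reduced form,*
$$|F_\phi(g)|\le\|\phi\|_*,\qquad |E_\phi(g)|\ll y\,[\phi].$$
*Also $F_\phi(gg')=F_{\omega(g')\phi}(g)$ for $g'\in G$. Hence $F_\phi$ is smooth on $\Gamma\backslash G$, and every derivative $YF_\phi=F_{\omega(Y)\phi}$ is bounded.*

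*Proof.* It suffices to consider adelic points $g=n(x_0)g_y\kappa_\theta\cdot k$ with $k\in\mathrm{SL}_2(\widehat{\mathbb Z})$. Only $r\in N^{-1}\mathbb Z$ then occur in (8), and each integral is a product of local integrals.

At $p\nmid N$, (6) and the evaluation of Ramanujan sums give the factor
$$(1-\chi(p)p^{-2s})\sum_{0\le i\le v_p(r)}(\chi(p)p^{1-2s})^i.\tag{9}$$
The product of these factors has a limit as $s\downarrow1$, and it is $O((1+|r|)^{1/2})$ uniformly for $1<s\le2$. For $r=0$ this holds because the product is $L(2s-1,\chi)/L(2s,\chi)$ with finitely many factors removed.

At $p\mid N$ the integrals converge absolutely for $s>\frac12$, so they are bounded independently of $r$. The real factor is
$$y^{1-s}e(rx_0)\int_{\mathbb R}\varphi_{s,\infty}(wn(x)\kappa_\theta)\,e(-ryx)\,dx.$$
The function $x\mapsto\varphi_{s,\infty}(wn(x)\kappa_\theta)$ and its first three derivatives are $O([\phi](1+x^2)^{-1})$. So this factor is $O(y^{1-s}(1+|r|y)^{-3}[\phi])$.

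Dominated convergence now gives the termwise limit, and $E_\phi(g)=\varphi(g)+O([\phi])$ for $y\ge\frac12$. Since $\varphi(g)\ll y[\phi]$, the bound for $E_\phi$ follows. At $s=1$ every term of (8) is equivariant in $\phi$ under right translation by $G$.

Finally, $\Theta_\phi(g)-\varphi(g)$ is a sum over the nonzero points $(u,v)$ of a fixed lattice, with terms
$$\ll y\,\big|\omega(\kappa_\theta)\phi\big(y^{3/2}u,\,y^{1/2}(v+ux_0)\big)\big|.$$
For $y\ge\frac12$ and $|x_0|\le\frac12$, the argument has length $\gg y^{1/2}|(u,v)|$. The sum is therefore bounded by a Schwartz seminorm of $\phi$. ∎

## 3. A summation formula

For a function $F$ on $\Gamma\backslash G$, write
$$\mathcal CF(g)=\frac1N\int_0^NF(n(x)g)\,e(-hx)\,dx.$$
Fix a real even $\eta\in C_c^\infty(\mathbb R)$ with $\int\eta=1$. For $W\in C_c^\infty(\mathbb R\setminus\{0\})$, put
$$\phi_W(u,v)=|u|\,W(u)\,\eta(v)\,e(Av^3/u),\qquad F_W=F_{\phi_W}.$$

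**Proposition 5.** *Let $X\ge1$ and $y=X^{-2/3}$. Uniformly for $W$ supported in a fixed compact subset of $\mathbb R\setminus\{0\}$,*
$$\sum_{c\ne0}S(f,c)W(c/X)=X^{4/3}\Big(\frac43k_0(f)\int W(u)|u|^{1/3}du+\mathcal CF_W(g_y)\Big)+O(X\|W\|_\infty).$$

*Proof.* We compute $\mathcal C\Theta_{\phi_W}(g_y)$ and $\mathcal CE_{\phi_W}(g_y)$.

*The theta function.* For $c\neq0$, (3) gives
$$\omega(n(x))\phi(c,v)\,e(-hx)=e\Big(\frac{q(v)-q(v+cx)}c\Big)\phi(c,v+cx).$$
On $\beta+\mathbb Z$, the function $e(q(v)/c)$ has period $|c|$. Its sum over a period is $S(f,c)(1+O(1/|c|))=S(f,c)+O(1)$. Split $v$ into classes modulo $c$ and unfold the $x$-integral. The terms with $u=c$ then contribute
$$\big(S(f,c)+O(1)\big)\,\frac1{|c|}\int_{\mathbb R}\phi(c,z)\,e(-q(z)/c)\,dz$$
to $\mathcal C\Theta_\phi(1)$.

Take $\phi=\omega(g_y)\phi_W$, so that $\phi(c,z)=y\,\phi_W(c/X,y^{1/2}z)$. This vanishes at $c=0$. For $c\ne0$ the cubic phases cancel, and the factor multiplying $S(f,c)+O(1)$ is
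$$X^{-4/3}W(c/X)\,\widehat\eta(hX^{1/3}/c)=X^{-4/3}W(c/X)\big(1+O(X^{-4/3})\big).$$
Using $|S(f,c)|\le|c|$, we get
$$X^{4/3}\,\mathcal C\Theta_{\phi_W}(g_y)=\sum_{c\ne0}S(f,c)W(c/X)+O(X\|W\|_\infty).\tag{10}$$

*The Eisenstein series.* Here $\varphi(g_y)=0$. By (5) and Lemma 4, $\mathcal CE_{\phi_W}(g_y)=J_\infty\prod_pJ_p$, where
$$J_p=\int_{\mathbb Q_p}I_p(x)\psi_p(-hx)\,dx,\qquad J_\infty=\int_{\mathbb R}\Big(\iint\omega(n(x)g_y)\phi_W\,du\,dv\Big)e(-hx)\,dx.$$
When $h=0$ this uses the convergence of the Euler product for $L(1,\chi)$.

By (3),
$$I_p(x)\psi_p(-hx)=\int_{\mathbb Z_p^2}\psi_p\Big(\frac{f(j-ux)-f(j)}u\Big)\,dj\,du.$$
Integrate over $|x|_p\le R$, substitute $z=j-ux$, and split according to $|u|_p=p^{-i}$. We have
$$\int_{|u|_p=p^{-i}}\psi_p(r/u)\frac{du}{|u|_p}=\mathbf 1_{v_p(r)\ge i}-\frac1p\mathbf 1_{v_p(r)\ge i-1}.$$
So we obtain the series (1), with the extra condition $|z-j|_p\le Rp^{-i}$ in its $i$th term. Let $R\to\infty$. Dominated convergence gives $J_p=k_p$. For $p\nmid3A$, (6) also shows that $J_p$ equals (9) with $s=1$ and $r=h$. This proves (2).

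At the real place, $n(x)g_y=g_yn(x/y)$ gives
$$J_\infty=\int_{\mathbb R}\iint|u|W(u)\eta(v)\,e\Big(\frac{A(v-ux)^3}u-hyx\Big)\,du\,dv\,dx.$$
The Airy integral $\int e(z^3+tz)\,dz$ converges locally uniformly in $t$ and is a smooth function of $t$. We may therefore integrate over $x$ first. With $z=v-ux$,
$$J_\infty=\iint W(u)\eta(v)\,e\Big(-\frac{hyv}u\Big)\int_{\mathbb R}e\Big(\frac{Az^3+hyz}u\Big)dz\,du\,dv=\frac{c_*}{A^{1/3}}\int W(u)|u|^{1/3}du+O(y\|W\|_\infty).$$
Now insert $\Theta=E+F$ in (10). ∎

## 4. A Poincaré series estimate

For $F$ on $\Gamma\backslash G$ and $T\ge1$, put
$$\mathcal N_T(F)=\sum_{|Y|\le2}T^{-|Y|}\|YF\|_{L^2(\Gamma\backslash G)}.$$
Let $\mu(F)$ be the mean value of $F$ if $h=0$, and let $\mu(F)=0$ if $h\ne0$.

**Lemma 6.** *Let $F$ be smooth and bounded, with bounded derivatives. For $0<y\le1$ and $1\le T\le y^{-1/2}$,*
$$\mathcal CF(g_y)-\mu(F)\ll\big(y^{1/2}T+(yT)^{1/4-\varepsilon}\big)\,\mathcal N_T(F).$$

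*Proof.* If $h=0$, subtract $\mu(F)$. Then $F$ and all its derivatives have mean zero.

Put $U(r,\theta)=\mathcal CF(g_{ye^r}\kappa_\theta)$ and $Q=[0,1/T]^2$. The fundamental theorem of calculus in each variable gives
$$|U(0,0)|\le T^2\int_Q\big(|U|+T^{-1}|U_r|+T^{-1}|U_\theta|+T^{-2}|U_{r\theta}|\big).$$
A derivative of $U$ of order $i$ is a combination, with bounded coefficients, of the corresponding functions for $YF$ with $|Y|=i$. It therefore suffices to prove
$$T^2\int_Q|U|\ll\big(y^{1/2}T+(yT)^{1/4-\varepsilon}\big)\|F\|_2.\tag{11}$$

Define $\sigma(n(x)g_{ye^r}\kappa_\theta)=e(hx)\sigma_0(r,\theta)$, where $\sigma_0$ is supported on $Q$, $|\sigma_0|\le1$, and $U\overline{\sigma_0}=|U|$ on $Q$. With $\Gamma_\infty=n(N\mathbb Z)$, let
$$P(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\sigma(\gamma g).$$
Haar measure in the coordinates $n(x)g_t\kappa_\theta$ is $t^{-2}dx\,dt\,d\theta$. Unfolding gives
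$$T^2\int_Q|U|\ll yT^2|\langle F,P\rangle|,\qquad\|\sigma\|^2_{L^2(\Gamma_\infty\backslash G)}\ll y^{-1}T^{-2}.\tag{12}$$

*Case $h=0$.* We may replace $P$ by its projection orthogonal to the constants. The Plancherel formula for incomplete Eisenstein series [GJ] bounds the norm of this projection by $O(\|\sigma\|_2)$. Indeed, the scattering operator is unitary, and the residual spectrum of a congruence subgroup consists of the constants. So (12) gives (11).

*Case $h\ne0$.* We follow Selberg's use of Kloosterman sums. Put $w_c=\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}$. The double coset decomposition gives
$$\|P\|_2^2=\|\sigma\|_2^2+\sum_{\substack{c\ne0\\N\mid c}}K(c)\int_G\sigma(w_cg)\overline{\sigma(g)}\,dg,\qquad K(c)=\sum_{\substack{a,d\bmod Nc\\ad\equiv1\ (Nc),\ a\equiv1\ (N)}}e\Big(\frac{h(a+d)}c\Big).$$
Detect $a\equiv1\pmod N$ by additive characters. Since $Nh$ is a fixed nonzero integer, Weil's bound for Kloosterman sums gives $K(c)\ll|c|^{1/2+\varepsilon}$.

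For $g=n(x)g_t\kappa_\theta$, the bottom rows of $g$ and $w_cg$ are
$$(0,t^{-1/2})\kappa_\theta\quad\text{and}\quad(ct^{1/2},\,cxt^{-1/2})\kappa_\theta.$$
If both matrices lie in the support of $\sigma$, then $t\asymp y$ and these rows differ by $O(y^{-1/2}/T)$. Hence $|c|\ll(yT)^{-1}$ and $|cx-1|\ll T^{-1}$. The integral over $G$ is thus $O(y^{-1}T^{-3}|c|^{-1})$. Summing over $c$ gives
$$y^2T^4\|P\|_2^2\ll yT^2+(yT)^{1/2-\varepsilon}.$$
Now (11) follows from (12) and Cauchy–Schwarz. ∎

## 5. A mean square bound

The sharp cutoff requires test functions at high frequency. A *packet* is a family
$$\phi_T(u,v)=\nu\big(T(u-u_0)\big)\,\phi_0(u,v)\qquad(T\ge1).$$
Here $u_0\ne0$, $\phi_0\in C_c^\infty(\mathbb R^2)$ and $\nu$ are fixed, and $\widehat\nu$ is smooth with support in $[\frac12,2]$ or in $[-2,-\frac12]$.

**Proposition 7.** *For every packet, $\mathcal N_T(F_{\phi_T})\ll T^{-1/2+\varepsilon}$.*

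*Proof.* By (3)–(5), $\operatorname{Lie}(G)$ acts through the span of
$$u\partial_v-6\pi iAv^2,\qquad3u\partial_u+v\partial_v+2,\qquad3v\partial_u+(6\pi iA)^{-1}\partial_v^2.$$
Each has order at most one in $u$. Hence $\omega(Y)\phi_T$ is a finite sum of packets multiplied by powers $T^i$ with $i\le|Y|$. It therefore suffices to show that $\|F_{\phi_T}\|_2^2\ll T^{-1+\varepsilon}$ for every packet. By Lemma 4 we may assume that $T$ is large. We also take $\varepsilon<1/10$.

*Step 1: a sum over binary cubic forms.* Define the Wigner transform
$$\mathcal W_\phi(a,b,c,d)=\iint\phi\big(a+\tfrac s2,b+\tfrac t2\big)\,\overline{\phi\big(a-\tfrac s2,b-\tfrac t2\big)}\;e\big(A(sd-3tc)\big)\,ds\,dt.$$
It has the standard covariance property
$$\mathcal W_{\omega(g)\phi}(\xi)=\mathcal W_\phi(\xi g),\tag{13}$$
which can be checked on the generators $n(x)$ and $w$ using (3) and (5).

Expand $|\Theta_\phi(1)|^2$ as a sum over pairs of points of $\mathbb Z\times(\beta+\mathbb Z)$. Their midpoint $(a,b)$ lies in $(0,\beta)+\frac12\mathbb Z^2$. For a fixed midpoint, their difference $(s,t)$ runs over a coset of $2\mathbb Z^2$. Poisson summation in $(s,t)$, followed by (13), gives
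$$|\Theta_\phi(g)|^2\le\sum_{\xi\in\mathcal L}|\mathcal W_\phi(\xi g)|,\qquad\mathcal L=(6A)^{-1}\mathbb Z^4.\tag{14}$$
The lattice $\mathcal L$ is invariant under $\mathrm{SL}_2(\mathbb Z)$.

*Step 2: localization.* Fourier inversion for $\nu$ gives
$$\mathcal W_{\phi_T}(a,b,c,d)=\int R\big(T(a-u_0),\lambda\big)\,\mathcal W_{\phi_0}(a,b,c,d+T\lambda/A)\,d\lambda,$$
where
$$R(z,\lambda)=\int\widehat\nu(\lambda+\tfrac\zeta2)\,\overline{\widehat\nu(\lambda-\tfrac\zeta2)}\,e(\zeta z)\,d\zeta.$$
Both $R$ and $\mathcal W_{\phi_0}$ are Schwartz functions, and $R$ vanishes unless $\frac12\le|\lambda|\le2$. Put
$$\mathcal B=\{|a-u_0|\le T^{\varepsilon-1},\ \ |b|,|c|\le T^\varepsilon,\ \ T/4\le A|d|\le4T\}.$$
Then, for every $L$,
$$\mathcal W_{\phi_T}(\xi)\ll_LT^{-1}\mathbf 1_{\mathcal B}(\xi)+T^{-L}(1+|\xi|)^{-5}.\tag{15}$$

*Step 3: counting.* The polynomial
$$\mathcal D(\xi)=a^2d^2-6abcd+4ac^3+4b^3d-3b^2c^2$$
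is $G$-invariant, being $-1/27$ times the discriminant. On $\mathcal B$ we have $\mathcal D\asymp T^2$ and $|\partial_d\mathcal D|\asymp T$.

We use two facts from [Sh]. First, $\mathbb R_{>0}\times G$ acts transitively on $\{\mathcal D>0\}$, with finite stabilizers. Second, there are $O(Z^{1+\varepsilon})$ classes of integral binary cubic forms with nonzero discriminant at most $Z$ in absolute value, reducible forms included.

The measure $da\,db\,dc/|\partial_d\mathcal D|$ on the level sets of $\mathcal D$ is invariant under $G$. It is also invariant under dilations, because $\mathcal D$ has degree four. So when $\mathcal D(\xi)>0$, its pullback under $g\mapsto\xi g$ is a multiple of Haar measure that does not depend on $\xi$. On a level set, each $(a,b,c)$ with $a\neq0$ gives at most two values of $d$. Hence
$$\operatorname{vol}\{g\in G:\xi g\in\mathcal B\}\ll T^{-2+3\varepsilon}.$$
This set is empty unless $0<\mathcal D(\xi)\ll T^2$, which holds for $O(T^{2+2\varepsilon})$ classes in $\mathcal L$. Unfolding gives
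$$\int_{\Gamma\backslash G}\sum_{\xi\in\mathcal L}\mathbf 1_{\mathcal B}(\xi g)\,dg\ll T^{5\varepsilon}.\tag{16}$$

*Step 4: the Eisenstein series.* Fourier inversion and (13) give
$$|\omega(\kappa_\theta)\phi_T(0)|^2=3A^2\iint\mathcal W_{\phi_T}\big((0,0,c,d)\kappa_\theta\big)\,dc\,dd.$$
The forms in this integral have $\mathcal D=0$, so they lie outside $\mathcal B$. By (15), the integral is $O_L(T^{-L})$. The same argument applies to the packets that make up $\omega(Y)\phi_T$. Thus $[\phi_T]\ll_LT^{-L}$ for every $L$.

*Step 5: conclusion.* There is a fixed $L_0$ with $\|\phi_T\|_*\ll T^{L_0}$. Write $g$ in reduced form. The part of $\Gamma\backslash G$ with $y>T^{2L_0+1}$ has volume $O(T^{-2L_0-1})$. By Lemma 4 it contributes $O(T^{-1})$ to $\|F_{\phi_T}\|_2^2$.

On the remaining part, use $|\xi g|\gg y^{-3/2}|\xi|$. Then (14), (15), Lemma 4 and Step 4 give
$$|F_{\phi_T}(g)|^2\ll_LT^{-1}\sum_{\xi\in\mathcal L}\mathbf 1_{\mathcal B}(\xi g)+T^{-L}y^8.$$
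Take $L$ large, apply (16), and rename $\varepsilon$. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

Extend $W$ to an even function and put $F=F_W$. By Proposition 5 it suffices to prove
$$\mathcal CF(g_y)\ll y^{1/2}\log(2/y)\qquad(0<y\le1).\tag{17}$$

The function $\phi_W$ is even, so (7) gives $F(-g)=-F(g)$. By Bargmann's classification, every unitary representation of $G$ on which $-1$ acts by $-1$ is tempered. In such a representation, the matrix coefficients of unit $\mathrm{SO}(2)$-eigenvectors are bounded by Harish-Chandra's function [CHH], and $\Xi(g_y)\ll y^{1/2}\log(2/y)$. Summing over $\mathrm{SO}(2)$-types costs one derivative of each vector. So for each fixed $P\in C_c^1(\Gamma\backslash G)$,
$$\int_{\Gamma\backslash G}F(gg_y)\overline{P(g)}\,dg\ll y^{1/2}\log(2/y).\tag{18}$$

We now use Margulis's thickening argument. Let $\bar n(z)$ be the transpose of $n(z)$, and let $\tau\in C_c^1(\mathbb R)$ be real. Take $P$ to be the Poincaré series of
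$$n(x)\,g_{e^r}\,\bar n(z)\longmapsto e(hx)\,e^r\tau(r)\,\eta(z),$$
extended by zero to $G$. Haar measure in these coordinates is $e^{-r}dx\,dr\,dz$, and $\bar n(z)g_y=g_y\bar n(yz)$. Put $U(r)=\mathcal CF(g_{ye^r})$. Since $F$ has bounded derivatives, the left side of (18) unfolds to $N\int U\tau+O(y)$. Hence
$$\int U\tau\ll y^{1/2}\log(2/y).$$
The same bound holds for $\int U'''\tau$, on replacing $F$ by its third derivative along the diagonal subgroup.

Choose a real $\tau_1\in C_c^1(\mathbb R)$ that is smooth away from $0$ and equals $-\frac12\max(r,0)^2$ near $0$. As a distribution, $\tau_1'''=-\delta_0+\tau_0$ with $\tau_0\in C_c^\infty(\mathbb R)$. Therefore
$$U(0)=\int U\tau_0+\int U'''\tau_1,$$
and (17) follows. ∎

### Proof of Theorem 1

*Short intervals.* For $p\nmid a$, Weil's bound gives $S(af,p)\ll p^{1/2}$, and Hua's bound [Va, Theorem 7.1] gives $S(af,p^i)\ll p^{i(2/3+\varepsilon)}$. By the Chinese remainder theorem, $S(f,c)\ll c^{1/2+\varepsilon}c_2^{1/6}$, where $c_2$ is the squarefull part of $c$. For $H\ge X^{2/3}$ and any $Z$, it follows that
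$$\sum_{\substack{1\le c\le2X\\|c-Z|\le H}}|S(f,c)|\ll X^{1/2+\varepsilon}\sum_{\substack{c_2\le2X\\c_2\text{ squarefull}}}c_2^{1/6}\Big(\frac H{c_2}+1\Big)\ll HX^{1/2+\varepsilon}.\tag{19}$$

*Decomposing the cutoff.* Let $I=(\frac12,1]$, and fix $V\in C_c^\infty(\frac14,2)$ equal to $1$ on $I$. Fix a Schwartz function $\rho$ such that $\widehat\rho$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\rho_T(u)=T\rho(Tu)$ and
$$W_1=V\cdot(\mathbf 1_I*\rho_1),\qquad W_T=V\cdot\big(\mathbf 1_I*(\rho_T-\rho_{T/2})\big)\quad(T=2,4,8,\dots).$$
For $T\ge2$,
$$W_T(u)=V(u)\big[\nu(T(u-\tfrac12))-\nu(T(u-1))\big],\qquad\widehat\nu(\zeta)=\frac{\widehat\rho(\zeta)-\widehat\rho(2\zeta)}{2\pi i\zeta}.$$
Splitting $\widehat\nu$ according to the sign of $\zeta$ writes $\phi_{W_T}$ as a sum of four packets.

Proposition 7, and Lemma 4 for $T=1$, give $\mathcal N_T(F_{W_T})\ll T^{-1/2+\varepsilon}$. In particular $\mu_T=\mu(F_{W_T})$ is $O(T^{-1/2+\varepsilon})$, so the dyadic sum $\mu=\sum_T\mu_T$ converges. It does not depend on $X$, and it is zero if $\Delta\ne0$.

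*Summing the pieces.* Let $y=X^{-2/3}$, and let $T_1$ be the largest power of $2$ not exceeding $X^{1/3}=y^{-1/2}$. For $T\le T_1$, Lemma 6 gives
$$\mathcal CF_{W_T}(g_y)-\mu_T\ll X^\varepsilon\big(y^{1/2}T^{1/2}+y^{1/4}T^{-1/4}\big)\ll X^{-1/6+\varepsilon}.$$
Also $\sum_{T>T_1}|\mu_T|\ll X^{-1/6+\varepsilon}$. So the function $W=\sum_{T\le T_1}W_T=V\cdot(\mathbf 1_I*\rho_{T_1})$ satisfies
$$\mathcal CF_W(g_y)=\mu+O(X^{-1/6+\varepsilon}).$$

Moreover $\|W\|_\infty\ll1$, and
$$|W(u)-\mathbf 1_I(u)|\ll(1+T_1|u-\tfrac12|)^{-2}+(1+T_1|u-1|)^{-2}.$$
Apply Proposition 5 to $W$, and then replace $W$ by $\mathbf 1_I$ in the sum and in the integral. By (19), with $H=2^iX^{2/3}$ for $i\geq 0$, the sum changes by $O(X^{7/6+\varepsilon})$. The integral term changes by $O(X^{4/3}/T_1)=O(X)$. We obtain
$$\sum_{X/2<c\le X}S(f,c)=\big((1-2^{-4/3})k_0(f)+\mu\big)X^{4/3}+O(X^{7/6+\varepsilon}).$$
Summing over $X,X/2,X/4,\dots$ proves the asymptotic formula, with
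$$k(f)=k_0(f)+\frac{\mu}{1-2^{-4/3}}.$$
If $\Delta\ne0$, then $k(f)=k_0(f)$. In every case, partial summation and comparison with Theorem 2 give $\operatorname{Re}k(f)=k_0(f)$. ∎

### Proof of Corollary 3

By (2), the product of the $k_p$ over $p\nmid3A$ is positive. Suppose $3\nmid A$ and take $p=3$. Then $M_{-1}=1$, because $|f(z)|_3\ge27$ for $z\notin\mathbb Z_3$. Also $M_i\ge3^{-i}$ for $i\ge0$. Hence
$$k_3=\frac23\sum_{i\ge0}M_i-\frac13\ge\frac23.\tag{20}$$
This proves the claim for monic $f$. The three examples all have $\Delta\ne0$.

Let $f_1=x^3+x$. For $z,j\in\mathbb Z_3$, the difference quotient of $f_1$ is congruent to $(z-j)^2+1$ modulo $3$, so it is a unit. Thus $f_1$ is an isometry of $\mathbb Z_3$. This gives $M_i=3^{-i}$ for $i\ge0$, so $k_3=\frac23$. By (2), the other factors multiply to $1/L(2,\chi)$.

Let $f=9x^3+x=f_1(3x)/3$. Then $f$ is an isometry of $3^{-1}\mathbb Z_3$, and $|f(z)|_3\ge81$ outside that set. Hence $M_i=3^{-i}$ for all $i\ge-1$, and $k_3=0$.

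Let $f=16x^3+8x^2-x=x((4x+1)^2-2)$ and $p=2$. For $j\in\mathbb Z_2$, the quantity $|f(z)-f(j)|_2$ equals $|z-j|_2$ when $|z|_2\le2$. It equals $2$ when $|z|_2=4$, and it is at least $32$ when $|z|_2\ge8$. Hence $M_{-1}=4$ and $M_i=2^{-i}$ for $i\ge0$, so $k_2=-1$. All other factors are positive by (2) and (20). ∎
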